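\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\def\P{\mathbb P}\def\A{\mathbb A}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\Gm{\mathbb G_m}\def\O{\mathcal O}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}\def\cW{\mathcal W}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cA{\mathcal A}
\def\cD{\mathcal D}\def\cJ{\mathcal J}\def\cR{\mathcal R}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\ep{\varepsilon}
\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\Mab}{Mab}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}\DeclareMathOperator{\codim}{codim}

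\begin{document}

\title[K-semistability of reducible varieties]{K-semistability of reducible varieties and of degenerations with vanishing Futaki invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe K-semistability of reduced equidimensional polarized schemes in terms of the normalization. Such a scheme is K-semistable if and only if it is nodal in codimension one and the components of its normalization, with the conductor as boundary, are K-semistable pairs of the same slope. When the slopes agree, its stability threshold is the minimum of the thresholds of these pairs. We then prove, for an arbitrary polarization, that a test configuration of a K-semistable normal $\Q$-Gorenstein variety has K-semistable central fibre whenever its Donaldson--Futaki invariant vanishes. As an application, every such normal test configuration splits the variety into K-semistable pairs of the same slope.
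\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and earlier work}

Degenerations of polarized varieties are often reducible, so it is important to know when a reducible variety is K-semistable. For the classical polarizations the answer is due to Odaka \cite{Oda12,Oda13}. A demi-normal $\Q$-Gorenstein variety which is canonically polarized or Calabi--Yau is K-semistable exactly when it is semi-log canonical, while a K-semistable Fano variety is normal. Arbitrary polarizations were treated in dimension one by Li--Wang \cite{LW}: a polarized nodal curve of genus at least two is K-stable if and only if its polarization is numerically proportional to the dualizing sheaf.

In higher dimension, a test configuration of a demi-normal variety induces one of its normalization, and the invariants can be compared (see \cite[\S3]{BHJ}). This gives a sufficient condition for K-semistability. The converse is not formal. A test configuration of the normalization usually induces different degenerations on the two sides of the conductor, and then it does not descend.

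Reducible varieties also arise when one studies a K-semistable manifold that is not polystable. In the toric case, Donaldson \cite[\S7]{Don} proposed that such a manifold should break into pieces carrying complete canonical metrics, and Sz\'ekelyhidi \cite{Sze} proved toric semistability of the pieces cut out by a piecewise linear optimal destabilizer. A splitting of this kind, with a real polarization, was recently described by Tian--Zhang \cite{TZ} for a fivefold of J.~Liu. The model for this picture is a basic fact of GIT: the limit of a semistable point under a one-parameter subgroup of weight zero is semistable. Its analogue for Fano varieties is due to Li--Wang--Xu \cite[Lemma 3.1]{LWX}. The GIT proof does not carry over, because the CM line bundle is not ample, and we know of no proof for general polarizations.

We therefore consider the following

\medskip
\noindent\textbf{Problem:} \emph{For an arbitrary polarization, decide K-semistability of a reducible variety from its components, and determine whether K-semistability survives in degenerations with vanishing Donaldson--Futaki invariant.}

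\subsection{Our results}

Let $X$ be a reduced projective scheme of pure dimension $n\ge1$, and let $L$ be an ample $\Q$-line bundle on it. Write $X^\nu=\coprod_iX_i$ for the normalization. Let $D=\sum_iD_i$ be the reduced divisor on $X^\nu$ lying over the codimension one part of the singular locus of $X$. The \emph{slope} of the pair $(X_i,D_i)$ is
$$S_i:=-n\,\frac{(K_{X_i}+D_i)\cdot L^{n-1}}{(L|_{X_i})^n}.$$
Our first result answers the first half of the Problem.

\begin{thmA}\label{A}
The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $(X,L)$ is K-semistable;
\item $X$ is nodal in codimension one, all the slopes $S_i$ coincide, and every $(X_i,D_i;L)$ is K-semistable.
\end{enumerate}
\end{thmA}

No $S_2$ or $\Q$-Gorenstein hypothesis is needed. The main new point is that (i) forces each pair to be K-semistable. In particular, the way in which the components are glued plays no role.

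There is a quantitative version. Denote by $\sigma$ the supremum of the real numbers $c$ such that the Donaldson--Futaki invariant of every test configuration is at least $c$ times its minimum norm. Uniform K-stability with respect to this norm \cite{Der} means that $\sigma>0$.

\begin{thmA}\label{B}
If $X$ is nodal in codimension one and the slopes $S_i$ coincide, then
$$\sigma(X,L)=\min_i\sigma(X_i,D_i;L).$$
\end{thmA}

Theorems \ref{A} and \ref{B} are proved in Section \ref{S:glue}. The next theorem concerns the second half of the Problem.

\begin{thmA}\label{C}
Assume that $(X,L)$ is K-semistable and that $K_{X^\nu}+D$ is $\Q$-Cartier. If $(\cX,\cL)$ is a test configuration with $\DF(\cX,\cL)=0$, then the polarized scheme $(\cX_0,\cL_0)$ is K-semistable.
\end{thmA}

The hypothesis on $K_{X^\nu}+D$ holds if $X$ is normal and $\Q$-Gorenstein, or semi-log canonical. Nothing is assumed on the singularities of $\cX$ or $\cX_0$.

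We now describe the proofs. For Theorems \ref{A} and \ref{B}, we truncate a test configuration of $X_i$ so that it becomes trivial along the conductor. It then descends to $X$, whatever the gluing is. The truncation is a toroidal modification, hence crepant for a boundary with coefficient one, and this makes its cost arbitrarily small.

For Theorem \ref{C}, we compose $\cX$ with a test configuration of $\cX_0$, as in \cite{LWX}. The result is a degeneration of $X$ without $\Gm$-action, that is, an arc in the sense of \cite{DR}. We show that if such a degeneration has negative invariant, then so does some test configuration (Theorem \ref{T:arc}). To this end we subtract a small multiple of the canonical class, specialize to a filtration, and add the canonical class back by passing to a log canonical model.

Some of these techniques have precedents. The minimal model program was applied to test configurations by Li--Xu \cite{LX}. Perturbations by the log canonical class appear in the log discrepancy models of Darvas--Zhang \cite{DZ}. The Claim in Section \ref{S:arc} is an algebraic form of the $L^{2/m}$ extension argument of Berndtsson--P\u aun \cite{BP}. For smooth varieties, an analytic counterpart of Theorem \ref{T:arc}, concerning geodesic rays, follows from the work of Trusiani \cite{Tru} (see \cite[Cor.~2.3]{TZ}); we do not use it.

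\subsection{Application: decomposition into semistable pieces}

Combining Theorems \ref{A} and \ref{C} gives the semistability part of Donaldson's picture, with no toric hypothesis.

\begin{thmA}\label{D}
Let $(X,L)$ be a K-semistable normal $\Q$-Gorenstein variety, and let $(\cX,\cL)$ be a normal test configuration with $\DF(\cX,\cL)=0$. Then $\cX_0$ is reduced and nodal in codimension one. Every component of its normalization, with the conductor as boundary, is a K-semistable pair with the same slope as $(X,L)$.
\end{thmA}

\subsection{Open problems}

We do not know whether the $\Q$-Cartier hypothesis in Theorem \ref{C} can be dropped. We also say nothing about the existence of degenerations with polystable pieces. The example studied in \cite{TZ} indicates that real polarizations are needed for this, and it would be interesting to extend Theorem \ref{D} to them.

\subsection{Outline of the paper}

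Section \ref{S:prel} fixes the notation and compares a variety with its normalization. Section \ref{S:trunc} contains the truncation, and Section \ref{S:glue} the proofs of Theorems \ref{A} and \ref{B}. In Section \ref{S:adj} we attach an adjoint test configuration to a filtration, and in Section \ref{S:arc} we use it to study arbitrary degenerations. Theorems \ref{C} and \ref{D} are proved in Section \ref{S:zero}. The Appendix contains a lattice point estimate.

\subsection*{Conventions}

The ground field $\Bbbk$ is algebraically closed of characteristic zero. A \emph{variety} is a reduced equidimensional projective scheme. A \emph{pair} $(Z,\Delta)$ consists of a normal irreducible variety and an effective $\Q$-divisor; $K_Z+\Delta$ need not be $\Q$-Cartier. We write $t$ for the coordinate on $\A^1\subset\P^1$, and we omit pull-backs from the notation. The integers $k$ and $m$ are always large and divisible.

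\section{Preliminaries on K-stability}\label{S:prel}

\subsection{Degenerations}

Let $(X,L)$ be a polarized scheme of dimension $n$. A \emph{degeneration} of $(X,L)$ is a flat projective morphism $\pi:\cX\to\P^1$, with a $\pi$-ample $\Q$-line bundle $\cL$ and an identification with $(X,L)\times(\P^1\setminus\{0\})$ away from $0$. It is a \emph{test configuration} if the action of $\Gm$ on $\P^1\setminus\{0\}$ extends to $(\cX,\cL)$. Put
$$w_\cX(m):=\deg\pi_*\O(m\cL)=\chi(\cX,m\cL)-\chi(X,mL),$$
and define $\kappa(X)$ and $\kappa(\cX)$ by
$$\chi(X,mL)=\frac{L^n}{n!}m^n-\frac{\kappa(X)}{2(n-1)!}m^{n-1}+\cdots,\qquad
w_\cX(m)=\frac{\cL^{n+1}}{(n+1)!}m^{n+1}-\frac{\kappa(\cX)}{2\,n!}m^n+\cdots.$$
The slope of $(X,L)$ and the Donaldson--Futaki invariant of $(\cX,\cL)$ are
$$S:=-\frac{n\,\kappa(X)}{L^n},\qquad \DF(\cX,\cL):=\kappa(\cX)+\frac{S}{n+1}\cL^{n+1}.$$
Our $\DF$ is $L^n$ times the one of \cite{BHJ}. We say that $(X,L)$ is \emph{K-semistable} if $\DF\ge0$ on all test configurations.

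The Rees construction identifies test configurations with finitely generated $\Z$-filtrations $F^\bullet$ of the section ring \cite[\S2]{BHJ}. Here $s\in F^j$ if and only if $t^{-j}s$ is regular over $\A^1$. If $F^0$ is the whole ring, then $w_\cX(m)=\sum_{j\ge1}\dim F^jH^0(X,mL)$.

When $X$ is a variety, the \emph{minimum norm} of a test configuration is
$$\|\cX\|:=L\cdot\cL^n-\frac n{n+1}\cL^{n+1}\ge0,$$
computed on a normal variety dominating both $\cX$ and $X\times\P^1$ (see \cite{Der} and \cite[\S7]{BHJ}). It is additive over the components of the normalization.

\subsection{Pairs}

The slope of a polarized pair $(Z,\Delta;L)$ is $S_Z:=-n(K_Z+\Delta)\cdot L^{n-1}/L^n$. For a normal degeneration $(\cZ,\cL)$ of $(Z,L)$, let $\Delta_\cZ$ be the closure of $\Delta\times(\P^1\setminus\{0\})$ and set
$$\DF(\cZ):=(K_{\cZ/\P^1}+\Delta_\cZ)\cdot\cL^n+\frac{S_Z}{n+1}\cL^{n+1},\qquad
\Mab(\cZ):=\DF(\cZ)-(\cZ_0-\cZ_{0,\rm red})\cdot\cL^n.$$
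Neither these numbers nor the norm change when a multiple of $\cZ_0$ is added to $\cL$. K-semistability and the threshold $\sigma$ of a pair are defined using normal test configurations.

\begin{fact}[{\cite[\S7 and \S9]{BHJ}, \cite{Oda13}}]\label{F:basic}
Let $\cZ$ be a normal test configuration of a pair.
\begin{enumerate}[(i)]
\item We have $\Mab(\cZ)\le\DF(\cZ)$, with equality if and only if $\cZ_0$ is reduced.
\item Normalized base change by $t\mapsto t^d$ multiplies $\Mab(\cZ)$, $\cL^{n+1}$ and $\|\cZ\|$ by $d$. For $d$ divisible enough, the new central fibre is reduced.
\item If the pair is K-semistable and $K_Z+\Delta$ is $\Q$-Cartier, then it is log canonical.
\end{enumerate}
\end{fact}

Parts (i) and (ii) only involve Weil divisors and the Hurwitz formula, so they need no $\Q$-Cartier hypothesis. They show that $\DF$ may be replaced by $\Mab$ in the definitions of K-semistability and of $\sigma$ for pairs.

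\subsection{Models and valuations}

Fix a log resolution $Y\to Z$ of a pair, and let $\Delta_Y$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. A \emph{model} is a projective birational morphism $\cY\to Y\times\P^1$, which is an isomorphism away from $0$, such that $\cY$ is smooth and
$$\Delta_\cY:=(\text{strict transform of }\Delta_Y\times\P^1)+\cY_{0,\rm red}$$
has simple normal crossing support. Put $\Lambda_\cY:=K_\cY+\Delta_\cY-\pi^*(K_{\P^1}+[0])$.

Every normal degeneration $(\cZ,\cL)$ is dominated by a model, which can be chosen $\Gm$-equivariant if $\cZ$ is a test configuration. On it, $\cL=L+\Phi$ with $\Phi$ supported on $\cY_0$. The projection formula gives
\begin{equation}\label{E:mab}
\Mab(\cZ)=\Lambda_\cY\cdot\cL^n+\frac{S_Z}{n+1}\cL^{n+1}.
\end{equation}

Let $\Val$ be the set of valuations $c\cdot\ord_E$, where $c\in\Q_{\ge0}$ and $E$ is a prime divisor over $Z$. The Gauss extension of $v\in\Val$ is $\tilde v(\sum f_jt^j):=\min_j(v(f_j)+j)$. When $K_Z+\Delta$ is $\Q$-Cartier, we denote log discrepancies by $A$.

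\begin{fact}[{\cite[\S4]{BHJ}}]\label{F:gauss}
The $\Gm$-invariant divisorial valuations $w$ over $Z\times\A^1$ with $w(t)=1$ are exactly the Gauss extensions, and each of them comes from a divisor on some equivariant model. The log discrepancy of $\tilde v$ with respect to $(Z,\Delta)\times\A^1$ is $A(v)+1$.
\end{fact}

\subsection{Comparison with the normalization}

Let $X$ be a variety, with normalization $\nu:X^\nu\to X$ and notation as in the Introduction. Put $V_i:=(L|_{X_i})^n$. For a singular point $p\in X$ of codimension one, let $\delta_p\ge1$ be the length of $(\nu_*\O_{X^\nu}/\O_X)_p$, and let $\beta_p:=\sum_{\nu(q)=p}[\Bbbk(q):\Bbbk(p)]$ be the number of branches. Since $\delta_p\ge\beta_p-1$, we have $2\delta_p\ge\beta_p$. Equality holds if and only if $(\delta_p,\beta_p)=(1,2)$, that is, if and only if $p$ is a node.

\begin{lemma}\label{L:compare}
\begin{enumerate}[(i)]
\item We have $S\sum V_i\le\sum S_iV_i$, with equality if and only if $X$ is nodal in codimension one.
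\item Assume that $X$ is nodal in codimension one and that the $S_i$ coincide. If $\cX$ is a degeneration of $(X,L)$ with normalization $\coprod\cX_i$, then $\DF(\cX)\ge\sum_i\DF(\cX_i)$, where $\cX_i$ is regarded as a degeneration of the pair $(X_i,D_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Asymptotic Riemann--Roch for $\O_{X^\nu}$ and for $\nu_*\O_{X^\nu}/\O_X$ gives
$$\kappa(X)=K_{X^\nu}\cdot L^{n-1}+\sum_p2\delta_p\,(\bar p\cdot L^{n-1}).$$
As $\nu_*D=\sum\beta_p\bar p$, part (i) follows.

In (ii) we have $S=S_i$ by (i). The same computation on $\cX$ shows that $\kappa(\cX)$ is $\sum K_{\cX_i/\P^1}\cdot\cL^n$ plus one term for each divisorial component of the non-normal locus. The horizontal components contribute $\sum(D_i)_{\cX_i}\cdot\cL^n$. The vertical ones contribute positively, because $\cL$ is relatively ample.
\end{proof}

\section{Test configurations that are trivial along the conductor}\label{S:trunc}

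In this section $(X,L)$ is any polarized variety, of slope $S$. We fix one of the pairs $(X_i,D_i)$ and call it $(Z,\Delta)$, so that $\Delta$ is reduced.

\begin{prop}\label{P:trunc}
Let $(\cZ,\cL)$ be a normal test configuration of $(Z,\Delta;L)$ such that $\cL=L+\Phi$ with $\Phi\ge0$. Then there are test configurations $\cX^{(j)}$ of $(X,L)$ and positive integers $d_j$ such that
$$\lim_j\frac{\DF(\cX^{(j)})}{d_j}=\Mab(\cZ)+\frac{S-S_Z}{n+1}\cL^{n+1},\qquad
\lim_j\frac{\|\cX^{(j)}\|}{d_j}=\|\cZ\|.$$
\end{prop}

\begin{proof}
Let $\fc$ be the conductor ideal, which is an ideal of both $\O_X$ and $\O_{X^\nu}$. Choose $Y$ so that $\fc\,\O_Y=\O_Y(-C)$. The support of $C$ lies in $\Delta_Y$ and contains the strict transform of $\Delta$. Fix $\ell>0$ such that $\ell L-C$ is globally generated.

Take an equivariant model $\cY$ dominating $\cZ$, and an integer $N>0$ with $\Phi\le N\cY_0$. Since $\Phi\ge0$, the bundle $\pi_*\O(m\cL)$ contains a trivial subsheaf of full rank. It is therefore globally generated, and $\cL$ is semiample.

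\medskip\noindent\underline{Step I:} the truncation.

For a rational number $0<\eta<1$, put
$$G:=(1-\eta)\Phi-\frac\eta\ell C.$$
The class $L+G=(1-\eta)\cL+\eta(L-C/\ell)$ is semiample. For $q$ divisible, let $g:\cY'\to\cY$ be the normalized blow-up of the fractional ideal $\O_\cY+\O_\cY(qG)$. It is an isomorphism away from $0$, since $G\le0$ there. The ideal pulls back to $\O_{\cY'}(q\Phi')$, where
$$\Phi'=\max\{0,g^*G\}$$
coefficientwise. Thus $\Phi'$ is vertical, and the effective divisors $\Phi'$ and $\Phi'-g^*G$ have disjoint supports.

The class $\cL':=L+\Phi'$ is semiample, because $\O(q\cL')$ is a quotient of $\O(qL)\oplus\O(q(L+G))$. Let $\cZ'$ be its relative ample model, a normal test configuration of $(Z,L)$.

The strict transform of $\Delta\times\P^1$ lies in the support of $\Phi'-g^*G$, so it does not meet $\Phi'$. Since $\dim\Delta=n-1$, we get
\begin{equation}\label{E:zero}
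\Delta_{\cZ'}\cdot\cL'^n=0.
\end{equation}

\medskip\noindent\underline{Step II:} $\cL'^{n+1}\to\cL^{n+1}$, $\|\cZ'\|\to\|\cZ\|$ and $\Mab(\cZ')\to\Mab(\cZ)$ as $\eta\to0$.

We have
$$L+G\le\cL'\le L+(1-\eta)\Phi,$$
in the sense that the differences are effective. All three classes are nef. The outer two are classes on the fixed model $\cY$, and they tend to $\cL$. By monotonicity of intersection numbers of nef classes, $\cL'^{n+1}\to\cL^{n+1}$, and $H\cdot\cL'^n\to H\cdot\cL^n$ for every nef class $H$ on $\cY$. By linearity, the latter holds for every class $H$ on $\cY$. Taking $H=L$ settles the norm.

The ideal that we blew up is locally monomial with respect to the reduced normal crossing divisor $\Delta_\cY$. Hence $g$ is toroidal, and
$$g^*(K_\cY+\Delta_\cY)=K_{\cY'}+g_*^{-1}\Delta_\cY+\operatorname{Exc}(g)_{\rm div},$$
where the last term is the reduced exceptional divisor. Consequently \eqref{E:mab} holds for $\cZ'$ with the \emph{fixed} class $\Lambda_\cY$. Taking $H=\Lambda_\cY$ concludes this step.

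\medskip\noindent\underline{Step III:} descent to $X$.

Fix $\eta$. Let $(\cZ'',\cL'')$ be a normalized base change of $\cZ'$, of degree $d$, with reduced central fibre. Let $F^\bullet$ be the filtration of $R^\nu:=\bigoplus_mH^0(X^\nu,mL)$ defined by $\cZ''$ on $Z$ and by the trivial test configuration on the other components. Since $\Phi'\ge0$, we have $F^0=R^\nu$. Put $R:=\bigoplus_mH^0(X,mL)$. We claim that
\begin{equation}\label{E:j0}
F^j\subset R\quad\text{for all }j\ge j_0,\text{ with }j_0\text{ independent of }m.
\end{equation}

Let $E$ be a component of $C$, and put $v:=(N\ell/\eta)\ord_E$. Then $\tilde v(G)\le0$, so $\tilde v(\Phi')=0$. Let $s\in F^j$ with $j\ge1$. Evaluating on $t^{-j}s$ the extension of $d\tilde v$ to the base change, we obtain $d\,v(s)\ge j$. Thus the order of $s$ along every component of $C$ grows at least linearly in $j$, uniformly in $m$. Now the push-forward of $\O_Y(-eC)$ to $Z$ is the integral closure of $\fc^e$, which lies in $\fc$ for $e\gg0$. Moreover $s$ vanishes on the other components of $X^\nu$. Hence $s$ is a section of $\fc\otimes\O(mL)$ for $j\gg0$, which proves \eqref{E:j0}.

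Consider the Rees algebra $\cR^\nu:=\bigoplus_jt^{-j}F^j$ and its subalgebra $\cR:=\cR^\nu\cap R[t^{\pm1}]$. By \eqref{E:j0}, a homogeneous element with $j\ge1$ has a power in $\cR$. The elements with $j\le0$ lie in $R^\nu[t]$, which is finite over $R[t]\subset\cR$. So the finitely generated algebra $\cR^\nu$ is finite over $\cR$, and $\cR$ is finitely generated by the Artin--Tate lemma. It defines a test configuration $\cX$ of $(X,L)$, whose normalization is the union of $\cZ''$ and of trivial test configurations. In particular $\|\cX\|=d\|\cZ'\|$.

Again by \eqref{E:j0},
$$0\le w_{\cZ''}(m)-w_\cX(m)\le j_0\dim(R^\nu_m/R_m)=O(m^{n-1}).$$
Hence the two leading coefficients of these polynomials agree, and
$$\DF(\cX)=K_{\cZ''/\P^1}\cdot\cL''^n+\frac S{n+1}\cL''^{n+1}.$$
By \eqref{E:zero} and Fact \ref{F:basic}, the right-hand side equals
$$d\Big(\Mab(\cZ')+\frac{S-S_Z}{n+1}\cL'^{n+1}\Big).$$
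We conclude by Step II.
\end{proof}

\section{Semistable reducible varieties}\label{S:glue}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{L:compare}(i), we have $S=S_i$ for every $i$. Suppose that $\DF\ge c\|\cdot\|$ for every pair $(X_i,D_i)$. Then the same holds for $X$, by Lemma \ref{L:compare}(ii) and the additivity of the norm.

Conversely, suppose that $\DF\ge c\|\cdot\|$ for $X$, and let $\cZ$ be a normal test configuration of $(X_i,D_i)$. After adding a multiple of the central fibre, we may apply Proposition \ref{P:trunc}. In the limit we get $\DF(\cZ)\ge\Mab(\cZ)\ge c\|\cZ\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(ii)$\Rightarrow$(i) is Lemma \ref{L:compare}(ii).

(i)$\Rightarrow$(ii). Apply Proposition \ref{P:trunc} to $\cZ=X_i\times\P^1$ with $\cL=L+\cZ_0$. Here $\Mab(\cZ)=0$ and $\cL^{n+1}=(n+1)V_i$, so K-semistability of $X$ gives $S\ge S_i$. This holds for every $i$. By Lemma \ref{L:compare}(i), all the $S_i$ equal $S$ and $X$ is nodal in codimension one. The pairs are then K-semistable by the case $c=0$ of the previous proof.
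\end{proof}

\section{Adjoint test configurations}\label{S:adj}

In this section $(Z,\Delta;L)$ is a log canonical polarized pair and $K:=K_Z+\Delta$. We fix a rational $\ep>0$ such that $L_\ep:=L-\ep K$ is ample, and an integer $N\ge1$.

Let $s_i$ be a basis of the sections of a globally generated line bundle, and let $a_i$ be integers. These data define a filtration $\chi$, which we view as the function $\chi(\sum c_is_i):=\min\{a_i:c_i\ne0\}$. For $v\in\Val$, put
\begin{equation}\label{E:phi}
\varphi_\chi(v):=\max_i\big(a_i-v(s_i)\big)=\max_{s\ne0}\big(\chi(s)-v(s)\big).
\end{equation}

Suppose now that $\chi$ is a filtration of $H^0(Z,kL_\ep)$ with $k\le a_i\le Nk$. Choose an equivariant model $\cY$ on which the sections $t^{-a_i}s_i$ generate, over $\A^1$, an invertible sheaf $\O(k\cN_\chi)$. Here $\cN_\chi=L_\ep+\Phi_\chi$ with $\Phi_\chi$ supported on $\cY_0$. Then $k\,\tilde v(\Phi_\chi)=\varphi_\chi(v)$ and $\cY_0\le\Phi_\chi\le N\cY_0$. The sections $t^{-j}s_i$, for $0\le j\le a_i$, generate $k\cN_\chi$ on the whole of $\cY$, so $\cN_\chi$ is nef.

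For $0\ne s\in H^0(Z,mL)$, define
$$\psi_m(s):=\inf_{v\in\Val}\Big(v(s)+m\ep A(v)+\frac mk\varphi_\chi(v)\Big).$$
We have $\psi_m\ge m$ because $A\ge0$ and $\varphi_\chi\ge k$. The trivial valuation gives $\psi_m\le Nm$.

We will use two results from the minimal model program.

\begin{fact}\label{F:mmp}
Let $(\cY,\Theta)$ be a $\Q$-factorial dlt pair with rational boundary, projective over a normal variety $T$.
\begin{enumerate}[(i)]
\item \cite[Thm.~1.1]{HX} Suppose that it has a good minimal model over an open subset $T^0\subset T$, and that every stratum of $\lfloor\Theta\rfloor$ meets the preimage of $T^0$. Then it has a good minimal model over $T$.
\item \cite[Thm.~3.4]{Bir} Suppose that $\cY\to T$ is birational and that $K_\cY+\Theta\sim_{\Q,T}\Gamma$, with $\Gamma$ effective and exceptional. Then a minimal model program over $T$ terminates and contracts $\Gamma$.
\end{enumerate}
\end{fact}

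\begin{prop}\label{P:adj}
The subspaces $\{\psi_m\ge j\}$ form the filtration of a normal test configuration $(\cZ',\cL')$ of $(Z,L)$. The number $W:=\cL'^{n+1}$ is positive, and
$$\frac{\Mab(\cZ')}{W}\le\frac1\ep\Bigg(1-\bigg(\frac{\cN_\chi^{n+1}}{W}\bigg)^{\frac1{n+1}}\Bigg)+\frac{S_Z}{n+1}.$$
\end{prop}

\begin{proof}
For a component $E$ of $\cY_0$, write $\ord_E=b_E\tilde v_E$ with $b_E=\ord_E(t)$. By Fact \ref{F:gauss},
$$\Lambda_\cY=K+\sum_{E\subset\cY_0}b_EA(v_E)E+\Gamma,$$
where $\Gamma$ is effective, horizontal and exceptional over $Z\times\P^1$. Put $\cA:=\cN_\chi+\ep\Lambda_\cY$. Then $t^{-j}s$ is a section of $m\cA$ over $\A^1$ if and only if
$$v(s)+m\ep A(v)+\frac mk\varphi_\chi(v)\ge j$$
for every $v$ of the form $v_E$. On a higher model, $\cA$ is replaced by its pull-back plus an effective exceptional divisor, so the sections do not change. Since every $v\in\Val$ appears on some model, the condition is equivalent to $\psi_m(s)\ge j$.

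We next construct the ample model of $\cA$ over $\P^1$. Choose a general $\Q$-divisor $H\sim_\Q\cN_\chi/\ep$ with small coefficients, and a small rational $\eta>0$. Set $\Theta:=\Delta_\cY-\eta\cY_0+H$. The pair $(\cY,\Theta)$ is log smooth, the strata of $\lfloor\Theta\rfloor$ dominate $\P^1$, and $K_\cY+\Theta\sim_{\Q,\P^1}\cA/\ep$.

Over $T^0:=\P^1\setminus\{0\}$, this class is $L/\ep+\Gamma$. Fact \ref{F:mmp}(ii), applied over $Z\times T^0$, gives a good minimal model over $T^0$. Fact \ref{F:mmp}(i) then gives one over $\P^1$. Hence $\cA$ has a relative ample model $(\cZ',\cL')$, and this is a normal test configuration with the stated filtration. Since $\psi_m\ge m$, the bundle $\pi_*\O(m\cL')$ is ample. So $\cL'$ is nef and $W>0$.

After passing to a higher model, we may assume that $\cY$ dominates $\cZ'$. Then $\cA-\cL'$ is exceptional over $\cZ'$, and therefore
$$\ep\,\Lambda_\cY\cdot\cL'^n=W-\cN_\chi\cdot\cL'^n\le W-W^{\frac n{n+1}}\big(\cN_\chi^{n+1}\big)^{\frac1{n+1}},$$
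by the Khovanskii--Teissier inequality for nef classes \cite[\S1.6]{Laz}. It remains to apply \eqref{E:mab}.
\end{proof}

\section{Degenerations without a torus action}\label{S:arc}

This section is devoted to the following result.

\begin{thm}\label{T:arc}
Let $(Z,\Delta;L)$ be a K-semistable pair with $K:=K_Z+\Delta$ $\Q$-Cartier. Then $\DF(\cZ)\ge0$ for every normal degeneration $(\cZ,\cL)$.
\end{thm}

We first recall the extension property of multiplier ideals, in the form we need (compare \cite[\S9.5]{Laz}). Given fractional ideals $\fa_1,\fa_2$ and rational numbers $c_1,c_2>0$, the multiplier ideal $\cJ(\fa_1^{c_1}\fa_2^{c_2})$ consists of the rational functions $f$ such that
$$\ord_E(f)+A(E)>c_1\ord_E(\fa_1)+c_2\ord_E(\fa_2)$$
for every prime divisor $E$ over the ambient variety. It suffices to check this on a log resolution. The boundary is always the pull-back of $\Delta$.

\begin{lemma}\label{L:ext}
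Let $\Sigma\subset\A^2_{x,y}$ be an affine open set containing $\{x=0\}$, and put $H:=Z\times\{x=0\}$. Let $B,B_1,B_2$ be line bundles on $Z$, with $B_1$ ample and $B\sim_\Q K+c_1B_1+c_2B_2$. Let $\fa_1,\fa_2$ be fractional ideals on $Z\times\Sigma$ which are trivial where $y\ne0$, and such that each $B_i\otimes\fa_i$ is globally generated. Then every section of $B\otimes\cJ(\fa_1|_H^{c_1}\fa_2|_H^{c_2})$ on $H$ extends to a section of $B\otimes\cJ(\fa_1^{c_1}\fa_2^{c_2})$ on $Z\times\Sigma$.
\end{lemma}

\begin{proof}
Take a log resolution $\mu:\cW\to Z\times\Sigma$ of $\Delta+H$ and of the two ideals. Write $\fa_i\O_\cW=\O(-F_i)$, and let $H'$ be the strict transform of $H$. Define $\Theta$ by
$$K_\cW+H'+\Theta=\mu^*(K+H)+c_1F_1+c_2F_2,$$
and put $\cD:=\mu^*B-\lfloor\Theta\rfloor$. Since $H$ is principal,
$$\cD-H'\sim_\Q K_\cW+\{\Theta\}+c_1(B_1-F_1)+c_2(B_2-F_2).$$
The sum of the last two terms is nef and big over $\Sigma$. By Kawamata--Viehweg vanishing, $H^0(\cW,\cD)\to H^0(H',\cD|_{H'})$ is surjective. By adjunction, the target is the space of sections of $B\otimes\cJ$ on $H$. The source is contained in the space of sections of $B\otimes\cJ$ on $Z\times\Sigma$, because $\mu^*H-H'$ is effective.
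\end{proof}

\begin{proof}[Proof of Theorem \ref{T:arc}]
The pair is log canonical by Fact \ref{F:basic}(iii). Assume, by contradiction, that $\DF(\cZ)<0$. Take a model $\cY$ dominating $\cZ$ and write $\cL=L+\Phi$. After adding a multiple of the central fibre, we may assume that $\cL$ is nef and big and that $2\cY_0\le\Phi\le N\cY_0$. Put $W_0:=\cL^{n+1}$.

\medskip\noindent\underline{Step I:} the choice of $\ep$.

Let $P:=\sum_{E\subset\cY_0}(A(E)-1)E$, with log discrepancies taken with respect to $(Z,\Delta)\times\P^1$. This divisor is effective, because $(Z\times\P^1,\Delta\times\P^1+Z\times\{0\})$ is log canonical. By the projection formula,
$$\DF(\cZ)=(K+P)\cdot\cL^n+\frac{S_Z}{n+1}W_0.$$
Set $\cM:=\cL-\ep(K+P)=L_\ep+\Phi-\ep P$. The volume function is differentiable on the big cone, and its derivative at the nef class $\cL$ is $(n+1)\cL^n$ \cite[Thm.~A]{BFJ}. Hence
\begin{equation}\label{E:eps}
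\frac1\ep\Bigg(1-\bigg(\frac{\vol(\cM)}{W_0}\bigg)^{\frac1{n+1}}\Bigg)+\frac{S_Z}{n+1}
\end{equation}
tends to $\DF(\cZ)/W_0<0$ as $\ep\to0$. We fix a rational $\ep>0$ such that \eqref{E:eps} is negative, $L_\ep$ is ample and $\Phi-\ep P\ge\cY_0$.

\medskip\noindent\underline{Step II:} two filtrations.

Let $O$ be the local ring of $\A^1$ at $0$. The stalk of $\pi_*\O(k\cM)$ at $0$ is a lattice in $H^0(Z,kL_\ep)\otimes\Bbbk(t)$. By the theory of elementary divisors, it equals $\bigoplus t^{-a_i}s_i(t)O$ for some basis $s_i(t)$ of $H^0(Z,kL_\ep)\otimes O$. Since $\cY_0\le\Phi-\ep P\le N\cY_0$, we have $k\le a_i\le Nk$. Let $\chi$ be the filtration with basis $s_i(0)$ and weights $a_i$. Then
$$\sum a_i=\deg\pi_*\O(k\cM)=h^0(\cY,k\cM)-h^0(Z,kL_\ep).$$
By Lemma \ref{L:count} of the Appendix, $\liminf_k\cN_\chi^{n+1}\ge\vol(\cM)$. So we can fix $k$ such that
\begin{equation}\label{E:k}
\frac1\ep\Bigg(1-\bigg(\frac{\cN_\chi^{n+1}}{W_0}\bigg)^{\frac1{n+1}}\Bigg)+\frac{S_Z}{n+1}<0.
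\end{equation}

In the same way, the stalk of $\pi_*\O(m\cL)$ equals $\bigoplus t^{-b_l}u_l(t)O$, with $b_l\ge0$. The basis $u_l(0)$ and the weights $b_l$ define a filtration $\theta$ of $H^0(Z,mL)$, and
\begin{equation}\label{E:theta}
\sum b_l=\frac{W_0}{(n+1)!}m^{n+1}+O(m^n).
\end{equation}

\medskip\noindent\underline{Step III:} comparison of $\psi_m$ and $\theta$.

Let $U\subset H^0(Z,mL)$ consist of the sections $s$ such that $v(s)+A(v)>0$ for every nontrivial $v\in\Val$. These are the sections of the multiplier ideal of $(Z,\Delta)$. That ideal is nonzero and does not depend on $m$, so $\codim U=O(m^{n-1})$.

\medskip\noindent\underline{Claim:} $\psi_m(s)\le\theta(s)$ for every nonzero $s\in U$.

\medskip
Put $r:=m\ep>1$, $c_1:=1/(k\ep)$ and $c_2:=1-1/r$. Then $mL\sim_\Q K+c_1(kL_\ep)+c_2(mL)$. Define
$$\alpha:=\inf_{v\in\Val}\big(v(s)+A(v)+c_1\varphi_\chi(v)+c_2\varphi_\theta(v)\big).$$
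By \eqref{E:phi}, we have $v(s)+\varphi_\theta(v)\ge\theta(s)$. Splitting $v(s)$ as $v(s)/r+c_2v(s)$, we get
$$\alpha\ge\frac1r\,\psi_m(s)+\Big(1-\frac1r\Big)\theta(s).$$
It is therefore enough to prove that $\theta(s)\ge j:=\lceil\alpha\rceil$.

Let $T\subset\A^1$ be an open neighbourhood of $0$ on which the $s_i(t)$ and the $u_l(t)$ are regular and form bases. Put $\Sigma:=\{(x,y):xy\in T\}$, and consider on $Z\times\Sigma$ the fractional ideals
$$\fa_1:=\big(y^{-a_i}s_i(xy)\big)_i,\qquad\fa_2:=\big(y^{-b_l}u_l(xy)\big)_l.$$
They satisfy the hypotheses of Lemma \ref{L:ext}, with $B=B_2=mL$ and $B_1=kL_\ep$.

On $H=Z\times\A^1_y$, the ideals are generated by the $y^{-a_i}s_i(0)$ and by the $y^{-b_l}u_l(0)$. They are $\Gm$-invariant, so their multiplier ideal can be tested on invariant divisors. The section $y^{-j}s$ satisfies the condition along horizontal divisors because $s\in U$. By Fact \ref{F:gauss}, the condition along vertical divisors reads
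$$v(s)-j+A(v)+1>-c_1\varphi_\chi(v)-c_2\varphi_\theta(v),$$
and it holds because $\alpha>j-1$. Lemma \ref{L:ext} now extends $y^{-j}s$ to a section of the multiplier ideal on $Z\times\Sigma$.

The ideals $\fa_1,\fa_2$ are invariant under the action $(x,y)\mapsto(z^{-1}x,zy)$ of $\Gm$, so we may take the extension to be homogeneous. It has poles only along $y=0$. Hence it has the form $y^{-j}s(xy)$, with $s(t)\in H^0(Z,mL)\otimes\O(T)$ and $s(0)=s$.

We now restrict to the open set $x\ne0$, which is $Z\times T\times\Gm$ with coordinates $t=xy$ and $x$. There the ideals are generated by the $t^{-a_i}s_i(t)$ and by the $t^{-b_l}u_l(t)$, which are local sections of $k\cM$ and $m\cL$. So $t^{-j}s(t)$ lies in the corresponding multiplier ideal on $Z\times T$. Denote by $\Phi_E$ and $P_E$ the coefficients along a component $E$ of $\cY_0$. We obtain
$$\ord_E\big(t^{-j}s(t)\big)+P_E+1>-c_1k(\Phi_E-\ep P_E)-c_2m\Phi_E=P_E-m\Phi_E.$$
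Since $m\Phi_E$ is an integer, this gives $\ord_E(t^{-j}s(t))+m\Phi_E\ge0$ for every $E$. Thus $t^{-j}s(t)$ belongs to $\bigoplus t^{-b_l}u_l(t)O$. Setting $t=0$, we see that $s$ is a combination of the $u_l(0)$ with $b_l\ge j$. The Claim is proved.

\medskip\noindent\underline{Step IV:} conclusion.

Let $(\cZ',\cL')$ be the test configuration attached to $\chi$ by Proposition \ref{P:adj}. By the Claim,
$$w_{\cZ'}(m)=\sum_{j=1}^{Nm}\dim\{\psi_m\ge j\}\le\sum_lb_l+Nm\codim U.$$
Letting $m\to\infty$ and using \eqref{E:theta}, we find $W=\cL'^{n+1}\le W_0$. The upper bound in Proposition \ref{P:adj} is an increasing function of $W$, so \eqref{E:k} gives $\Mab(\cZ')<0$. This contradicts K-semistability.
\end{proof}

\begin{coro}\label{C:arc}
Let $(X,L)$ be a K-semistable variety with $K_{X^\nu}+D$ $\Q$-Cartier. Then every degeneration of $(X,L)$ has $\DF\ge0$.
\end{coro}

\begin{proof}
By Theorem \ref{A}, Lemma \ref{L:compare}(ii) applies and each pair $(X_i,D_i;L)$ is K-semistable. Apply Theorem \ref{T:arc} to these pairs.
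\end{proof}

\section{Degenerations with vanishing Futaki invariant}\label{S:zero}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\cZ$ be a test configuration of $(\cX_0,\cL_0)$. Replace all the polarizations by a common large and divisible multiple. We may then assume that $X\subset\P^h$ is embedded by $|L|$ and that both test configurations come from one-parameter subgroups of $\mathrm{GL}_{h+1}$ \cite[\S2]{BHJ}. More precisely, $\cX$ is the flat closure of the family $\lambda(t)X$, with limit $\cX_0\subset\P^h$, and $\cZ$ is the flat closure of the family $\rho(t)\cX_0$. The subgroups $\lambda$ and $\rho$ need not commute.

For $p>0$, let $\cW$ be the flat closure over $\A^1$ of the family $\rho(t)\lambda(t^p)X$, compactified trivially at infinity. It is a degeneration of $(X,L)$.

Choose $m_0$ such that every subscheme of $\P^h$ with the Hilbert polynomial of $X$ is $m_0$-regular. For $m\ge m_0$, let $e_m$ be a Pl\"ucker vector of the $m$-th Hilbert point of $X$. If a degeneration comes from a family $\gamma(t)X$, then the degree of $\pi_*\O(m)$ is $-\ord_{t=0}(\gamma(t)e_m)$. This degree is a polynomial in $m\ge m_0$, of degree at most $n+1$. In particular,
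$$\lambda(t)e_m=t^{-w_\cX(m)}\big(e'_m+O(t)\big),$$
where $e_m'$ is a Pl\"ucker vector of $\cX_0$, and $\rho(t)e'_m$ has order $-w_\cZ(m)$.

For fixed $m$, the operator $\rho(t)$ lowers orders by a bounded amount. So, for $p\gg0$,
$$w_\cW(m)=p\,w_\cX(m)+w_\cZ(m).$$
Choose $p$ such that this holds for $n+2$ values of $m\ge m_0$. Then it is an identity of polynomials. Since $X$ and $\cX_0$ have the same Hilbert polynomial,
$$\DF(\cW)=p\DF(\cX)+\DF(\cZ)=\DF(\cZ).$$
The left-hand side is nonnegative by Corollary \ref{C:arc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We have $0\le\Mab(\cX)\le\DF(\cX)=0$, so $\cX_0$ is reduced by Fact \ref{F:basic}(i). It is equidimensional, and it is K-semistable by Theorem \ref{C}. Theorem \ref{A} shows that it is nodal in codimension one and that its components give K-semistable pairs of a common slope. By Lemma \ref{L:compare}(i), this is the slope of $\cX_0$, which equals that of $X$ by flatness.
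\end{proof}

\section{Appendix: a lattice point estimate}

We keep the notation of Section \ref{S:adj}.

\begin{lemma}\label{L:count}
There is a constant $c$, independent of $k$ and $\chi$, such that
$$\sum_ia_i\le\frac{k^{n+1}}{(n+1)!}\,\cN_\chi^{n+1}+c\,k^n.$$
\end{lemma}

\begin{proof}
Fix an admissible flag at a point of $Y\times(\P^1\setminus\{0\})$. It defines a flag on every model. Let $Q\subset\mathbb R^{n+1}$ be the Okounkov body of the nef and big line bundle $k\cN_\chi$. By \cite[Thm.~A and \S1]{LM}, the volume of $Q$ is $k^{n+1}\cN_\chi^{n+1}/(n+1)!$, and $Q$ contains at least $h^0(k\cN_\chi)\ge\sum a_i$ lattice points.

Since $\Phi_\chi\le N\cY_0$, the body $Q$ lies in $k$ times the Okounkov body of the fixed class $L_\ep+N(Y\times\{0\})$ on $Y\times\P^1$. Hence $Q\subset[0,bk]^{n+1}$, with $b$ independent of $k$ and $\chi$. Adding a unit coordinate segment to a convex body increases its volume by the volume of the corresponding projection. Therefore
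$$\#(Q\cap\Z^{n+1})\le\vol\big(Q+[0,1]^{n+1}\big)\le\vol(Q)+(n+1)(bk+1)^n.\qedhere$$
\end{proof}

\end{document}
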